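\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]

\newcommand{\dbar}{\overline{\partial}}
\newcommand{\ddbar}{\sqrt{-1}\partial\dbar}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\PSH}{\operatorname{PSH}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\sG}{\mathsf G}
\newcommand{\bE}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title{Optimal diameter and covering estimates in K\"ahler geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Green's function, the diameter and the volume of balls of an arbitrary K\"ahler metric are estimated in terms of the distribution of its volume density. The estimates are optimal up to a constant for every prescribed distribution, and they determine exactly which Orlicz conditions imply a diameter bound. Although small balls may have much less than Euclidean volume, covering numbers and eigenvalues are shown to satisfy bounds with the Euclidean exponent. In particular, Gromov-Hausdorff limits of $n$-dimensional K\"ahler metrics with bounded class and bounded $p$-Nash entropy, $p>n$, have finite $2n$-dimensional Hausdorff measure.
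\end{abstract}

\maketitle

\section{Introduction}

Guo, Phong, Song and Sturm \cite{GPSS1} discovered that in K\"ahler geometry an integral bound for the volume form can take the place of a lower bound for the Ricci curvature. Their main theorem controls the Green's function, the diameter and the volume of balls, assuming bounds for the K\"ahler class and for the $p$-Nash entropy with $p>n$, and a pointwise lower bound for the volume form. The last assumption was removed in \cite{Vu,GT,GPSS3}.

\smallskip
This paper answers two further questions. The first is to find the exact dependence of these quantities on the volume form. The second concerns dimension. The best non-collapsing exponent under an entropy bound is larger than the real dimension $2n$, and one may ask whether this excess shows up in the global size of the manifold, as measured by covering numbers or by eigenvalues. We prove that it does not.

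\medskip
Let $(X,\omega_X)$ be a compact connected K\"ahler manifold of complex dimension $n\ge1$, normalized so that $\mu_X=\omega_X^n$ is a probability measure. For a K\"ahler metric $\omega$ on $X$ we write
$$V_\omega=[\omega]^n,\qquad I_\omega=[\omega]\cdot[\omega_X]^{n-1},\qquad \mu=\frac{\omega^n}{V_\omega}=e^F\mu_X .$$
The $p$-Nash entropy is $\cN_p(\omega)=\int_X|F|^pd\mu$. The Green's function is determined by $\Delta_\omega G(x,\cdot)=-\delta_x+V_\omega^{-1}$, relative to the measure $\omega^n$, and $\int_XG(x,\cdot)\omega^n=0$. For $0<s\le1$ we set
$$F^*(s)=\inf\{t\ge0:\mu(F>t)\le s\},\qquad \Lambda(s)=\log\frac es+F^*(s).$$
Thus $F^*$ is the decreasing rearrangement of $F_+=\max(F,0)$ with respect to $\mu$. Our estimates are expressed through the integrals
\begin{equation}\label{defD}
\cG_\omega=\int_0^1s^{1/n}\Lambda(s)\frac{ds}s,\qquad
\cD_\omega(v)=\int_0^v\big(s^{1/n}\Lambda(s)\big)^{1/2}\frac{ds}s,\qquad \cD_\omega=\cD_\omega(1).
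\end{equation}

\begin{theorem}\label{main1}
There exists $C=C(X,\omega_X)$ such that the following bounds hold for every K\"ahler metric $\omega$ on $X$ and every $x\in X$.

{\rm (a)} The Green's function:
$$\int_X|G(x,\cdot)|\omega^n-V_\omega\inf_XG(x,\cdot)\le CI_\omega\cG_\omega,\qquad
\int_X|\nabla G(x,\cdot)|\omega^n\le CI_\omega^{1/2}\cD_\omega .$$

{\rm (b)} The diameter: $\diam(X,\omega)\le CI_\omega^{1/2}\cD_\omega$.

{\rm (c)} The volume of balls: for $0<R\le\diam(X,\omega)$,
$$R\le CI_\omega^{1/2}\,\cD_\omega\big(\mu(B_\omega(x,R))\big).$$
\end{theorem}

Suppose that $I_\omega\le A$ and $\cN_p(\omega)\le K$ with $p>n$. Then $F^*(s)\le(K/s)^{1/p}$, and we recover Theorem 1.1 of \cite{GPSS1}, with $\mu(B_\omega(x,R))\ge cR^{2np/(p-n)}$ for $R\le1$. If $e^F$ is bounded in $L^p(\mu_X)$ for some $p>1$, then $F^*(s)\le C\log(e/s)$, and (c) gives $\mu(B_\omega(x,R))\ge cR^{2n}/\log^n(e/R)$. These two volume bounds are due to W.~Zhang and Y.~Zhang \cite{ZZ1,ZZ2}, who also showed that they are optimal. The failure of the Euclidean Sobolev inequality for bounded densities is shown in \cite{GSS}.

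\smallskip
Our second theorem shows that the Euclidean exponent nevertheless governs the manifold as a whole. Let $r_N(\omega)$ be the infimum of the radii $R$ such that $X$ is covered by $N$ geodesic balls of radius $R$. Let $0=\lambda_0<\lambda_1\le\cdots$ be the eigenvalues of $-\Delta_\omega$.

\begin{theorem}\label{main2}
There exists $C=C(X,\omega_X)$ such that the following bounds hold for every K\"ahler metric $\omega$ on $X$.

{\rm (a)} The covering radii: for every $N\ge1$,
$$r_N(\omega)\le CI_\omega^{1/2}\cD_\omega\,N^{-1/2n}.$$

{\rm (b)} The average volume of balls: for every $R>0$,
$$\int_X\frac{d\mu(x)}{\mu(B_\omega(x,R))}\le1+C\,I_\omega^{n}\cD_\omega^{2n}R^{-2n}.$$

{\rm (c)} The eigenvalues: for every $j\ge1$,
$$j\le C\big(1+\cN_n(\omega)\big)\,(I_\omega\lambda_j)^n .$$
\end{theorem}

The case $N=1$ of (a) is the diameter bound. Under a bound for $\cN_p$ with $p>n$, the known volume and Sobolev estimates \cite{GPSS2,GPSS3,ZZ1} yield only $r_N\le CN^{-1/2n+1/2p}$ and $\lambda_j\ge cj^{1/n-1/p}$. Even for bounded densities, the optimal volume estimate loses a power of $\log N$ in $r_N$. Part (c) has the exponent of Weyl's law, and it needs only the endpoint entropy $p=n$. For $n=1$, where the Dirichlet integral is conformally invariant, it is essentially Solomyak's estimate \cite{So}.

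\smallskip
We next state in what sense the estimates are optimal. For a non-increasing function $\ell:(0,1]\to[0,\infty)$, let $\cG_\ell$, $\cD_\ell(v)$, $\cD_\ell\in(0,\infty]$ be given by (\ref{defD}) with $F^*$ replaced by $\ell$.

\begin{theorem}\label{main3}
There exist $c,C>0$ depending only on $(X,\omega_X)$ with the following property. For any $\ell$ as above, let $\mathcal K_\ell$ be the set of K\"ahler metrics $\omega\in[\omega_X]$ with $F^*\le\max(C,\ell)$. Taking suprema over $\omega\in\mathcal K_\ell$ and $x\in X$, we have

{\rm (a)} $\sup\int_X|G(x,\cdot)|\omega^n\ge c\,\cG_\ell$ and $\sup\int_X|\nabla G(x,\cdot)|\omega^n\ge c\,\cD_\ell$;

{\rm (b)} $\sup r_N(\omega)\ge c\,\cD_\ell N^{-1/2n}$ for every $N\ge1$;

{\rm (c)} $\sup\{R\le\diam(X,\omega):\mu(B_\omega(x,R))\le v\}\ge c\,\cD_\ell(v)$ for $0<v\le1$;

{\rm (d)} $\sup\lambda_1^{-1}\ge c\,v^{1/n}\ell(v)$ for $0<v\le1/2$.
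\end{theorem}

So Theorem \ref{main1} and Theorem \ref{main2}(a) are attained up to a constant, on every $X$ and for every profile. Taking $\ell(s)=s^{-1/p'}$ with $p<p'<n$ in (d) shows that no bound for $\cN_p$ with $p<n$ controls $\lambda_1$.

\medskip
We comment on the proofs. Comparison with an auxiliary Monge-Amp\`ere equation goes back to \cite{CC,GPT}. Equations with an exponential term were used for this purpose in \cite{GT}, and the barrier inequality of Lemma \ref{barrier} in \cite{GSS}. The authors of \cite{GSS} also remark that their techniques should lead to sharp bounds for the Green's function and the diameter. We apply the auxiliary equation to a single condenser and control its solution only outside a small set. This requires no $L^\infty$ estimate, and hence no hypothesis on $\omega$. Theorem \ref{main1} follows by truncation in the manner of Maz'ya \cite{Ma}.

Theorem \ref{main2} needs an additional idea. If there were too many condensers of small capacity, the auxiliary equation would produce a quasi-plurisubharmonic function which is low on a random selection of them and high on most of the others. Up to a controlled error, such functions come from a linear space of small dimension, and the uniform law of large numbers shows that they cannot detect a random selection.

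\section{Applications to Orlicz classes and metric limits}

\subsection{The case of Orlicz bounds}
Let $Q:[0,\infty)\to(0,\infty)$ be non-decreasing, and define
$$\mathcal V_Q(A,K)=\Big\{\omega:\ I_\omega\le A,\ \int_XQ(F_+)\,d\mu\le K\Big\}.$$

\begin{theorem}\label{orlicz}
{\rm (a)} The diameter is bounded on $\mathcal V_Q(A,K)$ for all $A,K$ if and only if
\begin{equation}\label{cond1}
\int_1^\infty\Big(\frac{t^n}{Q(t)}\Big)^{\frac1{2n-1}}\frac{dt}t<\infty .
\end{equation}
In this case $\cD_\omega$ and $\cG_\omega$ are bounded on $\mathcal V_Q(A,K)$, and $\mu(B_\omega(x,R))\ge c(Q,A,K,R)>0$ for every $R>0$.

{\rm (b)} The quantities $\int_X|G(x,\cdot)|\omega^n$ and $-V_\omega\inf G$ are bounded on $\mathcal V_Q(A,K)$ for all $A,K$ if and only if
$$\int_1^\infty\Big(\frac{t^n}{Q(t)}\Big)^{\frac1{n-1}}\frac{dt}t<\infty\quad(n\ge2),\qquad \sup_{t\ge1}\frac t{Q(t)}<\infty\quad(n=1).$$
\end{theorem}

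For densities in $L(\log L)^n(\log\log L)^q$, the diameter is therefore bounded exactly when $q>2n-1$. The bound was known for $q>2n$, by Guedj-Guenancia-Zeriahi \cite{GGZ} for compact sets of K\"ahler classes and by Liu \cite{Liu}. L.~Zhang and Z.~Zhang \cite{LZZ} refined the threshold $2n$ by iterated logarithms.

\subsection{The case of Gromov-Hausdorff limits}

\begin{corollary}\label{gh}
Let $\omega_i$ be K\"ahler metrics on $X$ with $I_{\omega_i}\le A$ and $\cD_{\omega_i}\le K$. Then a subsequence of $(X,\omega_i)$ converges in the Gromov-Hausdorff topology. Every limit has upper Minkowski dimension at most $2n$, and $2n$-dimensional Hausdorff measure at most $CA^nK^{2n}$.
\end{corollary}

Indeed, Theorem \ref{main2}(a) verifies Gromov's criterion, and the bound for $r_N$ passes to the limit. This strengthens Theorem 1.2 of \cite{GPSS1}. It applies in particular to the K\"ahler-Ricci flows for which entropy bounds are established in \cite[Sections 8, 9]{GPSS1}.

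\section{Normalizations and auxiliary equations}

\noindent{\em Conventions.} We use the Riemannian metric whose Laplacian is $\Delta u=\tr_\omega(\ddbar u)$. Unless stated otherwise, $c$ and $C$ are positive constants depending only on $(X,\omega_X)$. Rescaling $\omega$ does not change $\mu$ or $F$, and Theorems \ref{main1} and \ref{main2} are scale invariant. {\em Through Section \ref{seccov} we therefore assume $I_\omega=1$}, and we write $\cG,\cD$ for $\cG_\omega,\cD_\omega$.

\smallskip
By \cite[Proposition 3.1]{GPSS1}, there is $C_0=C_0(X,\omega_X)$ such that $[\omega]$ contains a smooth form $\theta\le C_0\omega_X$. We fix such a form.

\begin{lemma}\label{tail}
There exists $C_*=C_*(X,\omega_X)$ such that for $\psi\in\PSH(X,C_0\omega_X)$, $t\ge0$ and $0<\sigma\le1$,
$$\mu\Big(\{F\le t\}\cap\big\{\psi<\sup_X\psi-C_*\big(t+\log\tfrac e\sigma\big)\big\}\Big)\le\sigma .$$
\end{lemma}

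\begin{proof}
By \cite{Ti}, there are $\alpha>0$ and $C\ge1$ with $\int_Xe^{-\alpha(\psi-\sup\psi)}d\mu_X\le C$ for all such $\psi$. Since $\mu\le e^t\mu_X$ on $\{F\le t\}$, it suffices to take $\alpha C_*=1+\log C$ and to apply Chebyshev's inequality.
\end{proof}

Let $\omega'$ be a K\"ahler metric, $\rho>0$ a smooth function and $T>0$. By the theorem of Aubin and Yau \cite{Au,Y}, the equation
\begin{equation}\label{AY}
(\omega'+\ddbar h)^n=e^{h/T}\rho\,(\omega')^n,\qquad\omega'+\ddbar h>0,
\end{equation}
has a smooth solution. If $\rho\ge1$, then $h\le0$ by the maximum principle.

\begin{lemma}\label{barrier}
If $h\le0$ is smooth, $T>0$ and $u$ is Lipschitz, then
$$\int_X|\nabla u|^2d\mu\ge\int_Xu^2\frac{\Delta h}{T-h}\,d\mu .$$
\end{lemma}

\begin{proof}
Put $g=T-h$. After integration by parts, the right side equals $\int_X(|\nabla u|^2-|\nabla u-u\nabla\log g|^2)d\mu$.
\end{proof}

Finally, the monotonicity of $\Lambda$ shows that for fixed $b>0$ and $0<\epsilon\le1$,
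\begin{equation}\label{dyadic}
\sum_{j\ge0}\Big((2^{-j}v)^{1/n}\Lambda(\epsilon2^{-j}v)\Big)^b\asymp\int_0^v\big(s^{1/n}\Lambda(s)\big)^b\frac{ds}s,\qquad0<v\le1,
\end{equation}
with constants depending only on $n,b,\epsilon$. In particular $\cG\le C\cD^2$ and $\cD(v)\le C\cD(v/2)$.

\section{A capacity estimate}

\begin{proposition}\label{cap}
There exist $\epsilon_0=\epsilon_0(n)>0$ and $c>0$ with the following property. Let $u$ be a Lipschitz function with $\mu(u>0)\le1/2$ and $\mu(u\ge1)\ge m>0$. If $t\ge0$ satisfies
$$\mu(F>t)\le\epsilon_0,\qquad\mu(\{F>t\}\cap\{u>0\})\le\epsilon_0m,$$
then
$$\int_X|\nabla u|^2d\mu\ge\frac{c\,m^{1-1/n}}{t+\log(e/m)} .$$
In particular, taking $t=F^*(\epsilon_0m)$,
\begin{equation}\label{cap1}
\int_X|\nabla u|^2d\mu\ge\frac{c\,m^{1-1/n}}{\Lambda(\epsilon_0m)} .
\end{equation}
\end{proposition}

\begin{proof}
Let $\Omega=\{u\ge1/2\}$, and choose a compact set $E\subset\{u\ge1\}$ with $\mu(E)=m$. Replacing $u$ by $\min\{1,(2u-1)_+\}$, we may assume that $0\le u\le1$, that $u=1$ on $E$, and that $u=0$ outside $\Omega$. The function $\rho_1=1+5\cdot\one_\Omega+m^{-1}\one_E$ is upper semicontinuous, so there is a smooth $\rho\ge\rho_1$ with $\int_X(\rho-\rho_1)d\mu\le\epsilon_0$. Put
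$$H=C_*\Big(t+\log\frac e{\epsilon_0m}\Big),\qquad T=100H,$$
and let $h\le0$ solve (\ref{AY}) with $\omega'=\omega$.

Write $\omega=\theta+\ddbar\varphi$ with $\sup\varphi=0$. Let $a=\sup(\varphi+h)$ and
$$Z=\{F>t\}\cup\{\varphi<-H\}\cup\{\varphi+h<a-H\}.$$
Lemma \ref{tail} gives $\mu(Z)\le3\epsilon_0$ and $\mu(Z\cap\Omega)\le3\epsilon_0m$. As $m\le1/2$, it follows that $\int_Z\rho\,d\mu\le15\epsilon_0$. Moreover $\int_X\rho\,d\mu\le\frac92+\epsilon_0$, and $|h-a|\le H$ outside $Z$. Integrating the equation, we obtain
$$1=\int_Xe^{h/T}\rho\,d\mu\le15\epsilon_0+\Big(\frac92+\epsilon_0\Big)e^{(a+H)/T}.$$
If $\epsilon_0\le10^{-3}$, this implies that $e^{h/T}\ge1/5$, and hence $T-h\le3T$, outside $Z$.

By the arithmetic-geometric mean inequality, $\Delta h\ge n\big((e^{h/T}\rho)^{1/n}-1\big)$. Therefore $\Delta h\ge-n$ on $X$, $\Delta h\ge0$ on $\Omega\setminus Z$, and
$$\Delta h\ge n\Big(\big(1+\tfrac1{5m}\big)^{1/n}-1\Big)\ge c_nm^{-1/n}\quad\text{on }E\setminus Z,$$
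with $c_n>0$ depending only on $n$. Lemma \ref{barrier} now yields
$$T\int_X|\nabla u|^2d\mu\ge\frac{c_n}3(1-3\epsilon_0)m^{1-1/n}-3n\epsilon_0m\ge\frac{c_n}6m^{1-1/n},$$
provided $\epsilon_0$ is small in terms of $n$.
\end{proof}

\section{Green's function, diameter and volume estimates}\label{secgreen}

\begin{proof}[Proof of Theorem \ref{main1}(a)]
Let $\sG=V_\omega G(x,\cdot)$. For Lipschitz $u$, Green's formula reads
\begin{equation}\label{green}
\int_X\langle\nabla u,\nabla\sG\rangle\,d\mu=u(x)-\int_Xu\,d\mu .
\end{equation}
For $t<t'$, the function $u_{t,t'}=\min\{1,(\sG-t)_+/(t'-t)\}$ is Lipschitz and equals $1$ near $x$. Hence
\begin{equation}\label{flux}
(t'-t)\int_X|\nabla u_{t,t'}|^2d\mu=1-\int_Xu_{t,t'}\,d\mu\le\mu(\sG<t')\le1 .
\end{equation}
Since $\Delta\sG=1$ away from $x$, the level sets of $\sG$ have measure zero. Define $g(s)$ for $0<s<1$ by $\mu(\sG>g(s))=s$, and set $g(1)=\inf\sG$. The function $g$ is continuous and strictly decreasing.

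For $s<1/2$, we apply (\ref{cap1}) and (\ref{flux}) to $u_{g(1/2),g(s)}$ and find
$$g(s)-g(1/2)\le Cs^{1/n-1}\Lambda(\epsilon_0s).$$
For $j\ge1$, we apply them to $1-u_{t,t'}$ with $t=g(1-2^{-j-1})$ and $t'=g(1-2^{-j})$. This gives $t'-t\le C2^{-j/n}\Lambda(\epsilon_02^{-j-1})$. Summing by (\ref{dyadic}), we get $g(1/2)-\inf\sG\le C\cG$. Altogether,
\begin{equation}\label{gs}
g(s)-\inf\sG\le C\cG+Cs^{1/n-1}\Lambda(\epsilon_0s),\qquad0<s<1 .
\end{equation}
Since $\int_0^1g\,ds=\int_X\sG\,d\mu=0$, integration of (\ref{gs}) gives $-\inf\sG\le C\cG$. Then $\int_X|\sG|\,d\mu\le-2\inf\sG\le C\cG$.

For the gradient, let $S_j=\{g(2^{-j})<\sG<g(2^{-j-1})\}$, $j\ge0$. By (\ref{flux}), $\int_{S_j}|\nabla\sG|^2d\mu\le g(2^{-j-1})-\inf\sG$. The Cauchy-Schwarz inequality and (\ref{gs}) give
$$\int_X|\nabla\sG|\,d\mu\le C\sum_{j\ge0}\Big(2^{-j}\cG+2^{-j/n}\Lambda(\epsilon_02^{-j-1})\Big)^{1/2}\le C\cD .\qedhere$$
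\end{proof}

The following decomposition of a ball will be used twice. Suppose $\mu(B_\omega(x,R))\le v\le1/2$. For $j\ge0$ set
\begin{equation}\label{shells}
\begin{gathered}
v_j=2^{-j}v,\qquad R_j=\sup\{r\le R:\mu(B_\omega(x,r))\le v_j\},\\
w_j=R_j-R_{j+1}.
\end{gathered}
\end{equation}
Then $R=\sum_jw_j$. Geodesic spheres have measure zero. So if $w_j>0$, the function $u_j=\min\{1,(R_j-d_\omega(x,\cdot))_+/w_j\}$ satisfies
\begin{equation}\label{shells2}
\{u_j>0\}\subset B_\omega(x,R),\qquad\mu(u_j=1)=v_{j+1},\qquad\int_X|\nabla u_j|^2d\mu\le\frac{v_j}{w_j^2}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{main1}(b) and (c)]
Suppose first that $v=\mu(B_\omega(x,R))\le1/2$. By (\ref{cap1}) and (\ref{shells2}), $w_j^2\le Cv_j^{1/n}\Lambda(\epsilon_0v_{j+1})$. Hence $R\le C\cD(v)$ by (\ref{dyadic}). There are two disjoint balls of radius $\frac12\diam(X,\omega)$, and one of them has measure at most $1/2$. Thus $\diam(X,\omega)\le C\cD(1/2)$. This proves (b), and also (c) in the remaining case $v>1/2$.
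\end{proof}

\section{Finite dimensional approximation of potentials}

We fix finitely many holomorphic charts, each defined near $\{|z|\le4\}$, whose unit balls cover $X$. In any one of them we write $B_r=\{|z|<r\}$.

The next proposition says that at accuracy $1/k$, potentials below and close to a given one are described by $O(k^n)$ linear parameters. Step 1 of its proof uses the approximation of K\"ahler classes by integral classes, as in \cite{La}, and the spectral gap for Dirac operators, as in \cite{BU,MM}. Step 2 is in the spirit of Demailly's approximation theorem \cite{De}. For related results on the metric entropy of K\"ahler potentials, see \cite{Hi}.

\begin{proposition}\label{approx}
There exist $C,k_0$ with the following property. Let $k\ge k_0$ and $L\ge1$ be real, and let $\Phi\in\PSH(X,C_0\omega_X)$ be smooth with $-L\le\Phi\le0$. Then there is a real vector space $W$ of smooth functions on $B_1$, with $\dim W\le Ck^n$, such that the following holds. For every continuous $\Psi\in\PSH(X,C_0\omega_X)$ with $\Phi-1\le\Psi\le\Phi$, and every finite measure $\nu$ on $B_1$, there are a smooth real function $g$ on $B_1$ and $w\in W$ with
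\begin{enumerate}
\item $\nu\big(g\ge e^{k(\Psi-\Phi)/2}\big)\ge\frac1{10}\nu(B_1)$,
\item $\int_{B_1}g^2e^{k(\Phi-\Psi)}d\mu_X\le CL^n$,
\item $\int_{B_1}(g-w)^2d\mu_X\le CL^n/k$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix a local potential $\varrho$ of $\omega_X$ in the chart, and put
$$\phi=k\big((C_0+1)\varrho+\Phi\big),\qquad\psi=k\big((C_0+1)\varrho+\Psi\big).$$
Both $\ddbar\phi$ and $\ddbar\psi$ are at least $k\omega_X$.

\medskip\noindent{\bf Step 1.} We construct $W$ so that for every holomorphic $f$ on $B_2$ there is $w\in W$ with
\begin{equation}\label{dist}
\int_{B_1}\big(e^{-\phi/2}\operatorname{Re}f-w\big)^2d\mu_X\le\frac Ck\int_{B_2}|f|^2e^{-\phi}d\mu_X .
\end{equation}
Fix closed real $2$-forms $\beta_i$ such that the classes $[\beta_i/2\pi]$ form a basis of the integral lattice in $H^2(X,\mathbb R)$. There is a combination $\beta$ of the $\beta_i$, with coefficients in $[-1,1]$, such that
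$$\Theta=k\big((C_0+1)\omega_X+\ddbar\Phi\big)+\beta$$
has periods in $2\pi\mathbb Z$. Hence $\Theta=\sqrt{-1}\nabla^2$ for a unitary connection $\nabla$ on a smooth Hermitian line bundle $\mathcal L$. Let $\nabla''$ be its $(0,1)$-part, and consider the elliptic operator $D=\nabla''+(\nabla'')^*$ on $\bigoplus_q\Lambda^{n,q}\otimes\mathcal L$. Norms and adjoints are taken with respect to $\omega_X$.

The K\"ahler identities hold for any unitary connection, because they are of first order and the connection form can be made to vanish at any given point. They give the Bochner-Kodaira-Nakano inequality with curvature term $\Theta^{1,1}\ge(k-C)\omega_X$. So $\nabla''(\nabla'')^*+(\nabla'')^*\nabla''\ge q(k-C)$ on $(n,q)$-forms. The operator $D^2$ differs from this Laplacian by $(\nabla'')^2$ and its adjoint. These have order zero and norm at most $C$, since $\Theta^{0,2}=\beta^{0,2}$. Thus for $k\ge k_0$ we have $D^2\ge k/2$ on forms with $q$ odd.

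Let $D^+$ be the restriction of $D$ to forms with $q$ even. Its cokernel is zero, so the index theorem gives
$$\dim\ker D^+=\int_X\operatorname{Td}(X)\operatorname{ch}(K_X\otimes\mathcal L)\le Ck^n .$$
The nonzero spectra of $D^2$ on even and on odd forms coincide. If $\Pi$ is the orthogonal projection onto $\ker D^+$, we conclude that
\begin{equation}\label{gap}
\|\sigma-\Pi\sigma\|^2\le\frac2k\|\nabla''\sigma\|^2\qquad\text{for $\mathcal L$-valued $(n,0)$-forms }\sigma .
\end{equation}
The constants do not depend on $\Phi$.

On $B_2$ write $\beta=db$ with $b$ real and $|b|\le C$. There is a unitary frame $\mathsf e$ on $B_2$ with $\nabla\mathsf e=\big(\frac12(\dbar\phi-\partial\phi)-\sqrt{-1}\,b\big)\mathsf e$, since this connection form has the right curvature. Then $\nabla''(e^{-\phi/2}\mathsf e)=-\sqrt{-1}\,b^{0,1}e^{-\phi/2}\mathsf e$. Let $\zeta$ be a fixed cut-off function, supported in $B_2$ and equal to $1$ on $B_1$, and let $dz=dz_1\wedge\dots\wedge dz_n$. The form $\sigma=\zeta fe^{-\phi/2}dz\otimes\mathsf e$ satisfies
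$$\|\nabla''\sigma\|^2\le C\int_{B_2}|f|^2e^{-\phi}d\mu_X .$$
Let $W$ consist of the real parts of the coefficients of $dz\otimes\mathsf e$ in the elements of $\ker D^+$. Then (\ref{dist}) follows from (\ref{gap}).

\medskip\noindent{\bf Step 2.} We construct a finite dimensional Hilbert space of polynomials adapted to $\psi$. For a small fixed $\delta>0$, the function $\psi_1=\psi-\delta k\log(1+|z|^2)$ is plurisubharmonic on $B_4$, and $|\psi_1|\le CkL$. For a large fixed $C'$, the function $\max\{\psi_1,C'kL\log(|z|/3)\}$ equals $\psi_1$ on $B_2$ and equals its second argument near $\partial B_4$. We extend it to $\mathbb C^n$ by the second argument, add back $\delta k\log(1+|z|^2)$, and call the result $\tilde\psi$. Thus $\tilde\psi=\psi$ on $B_2$. The space $\mathcal H$ of entire functions in $L^2(\mathbb C^n,e^{-\tilde\psi})$ consists of polynomials of degree at most $CkL$, so $\dim\mathcal H\le C(kL)^n$. We claim that an orthonormal basis $(f_i)$ satisfies
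\begin{equation}\label{berg}
\sum_i|f_i(x)|^2\ge c_1k^ne^{\psi(x)},\qquad x\in B_1,
\end{equation}
for some $c_1=c_1(X,\omega_X)>0$.

For any continuous plurisubharmonic $\chi$ on $\mathbb C^n$, there is an entire $f$ with
\begin{equation}\label{OT}
f(0)=1,\qquad\int_{\mathbb C^n}|f|^2e^{-\chi}(1+|z|^2)^{-n-2}\le C(n)e^{-\chi(0)} .
\end{equation}
Indeed, the Ohsawa-Takegoshi theorem \cite{OT} gives such a function on the unit ball. One cuts it off and corrects it by H\"ormander's theorem \cite[Theorem 4.4.2]{Ho} with the weight $\chi+n\log|z|^2$.

For $a\ge1$ and $x\in B_1$, a comparison of eigenvalues gives
$$\ddbar\log(1+a|z-x|^2)\le a\ddbar\log(1+|z-x|^2)\le C(n)\,a\ddbar\log(1+|z|^2).$$
So $\chi=\tilde\psi-(n+2)\log(1+a|z-x|^2)$ is plurisubharmonic when $a$ is a small fixed multiple of $k$, and $a\ge1$ if $k_0$ is large. We apply (\ref{OT}) in the variable $\sqrt a(z-x)$. This gives $f\in\mathcal H$ with $f(x)=1$ and $\|f\|^2\le Ck^{-n}e^{-\psi(x)}$, which proves (\ref{berg}).

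\medskip\noindent{\bf Step 3.} Let $f=(c_1k^n)^{-1/2}\sum\gamma_if_i$, where the real and imaginary parts of the $\gamma_i$ are independent standard Gaussians. Put $g=e^{-\phi/2}\operatorname{Re}f$. By (\ref{berg}), $g(x)$ is a centered Gaussian of variance at least $e^{k(\Psi-\Phi)(x)}$. It exceeds $e^{k(\Psi-\Phi)(x)/2}$ with probability at least $0.15$. Integrating in $\nu$, we see that (1) holds with probability at least $0.05$.

On the other hand $\bE\|f\|^2\le CL^n$. So with probability at least $0.99$ we have $\int_{B_2}|f|^2e^{-\psi}d\mu_X\le CL^n$. We fix $f$ in the intersection of the two events. Then (2) is immediate, and (3) follows from (\ref{dist}) because $\psi\le\phi$.
\end{proof}

\section{A capacity estimate for families}

We now show that for $N$ essentially disjoint condensers, $\Lambda(\epsilon_0m)$ in (\ref{cap1}) can be replaced by $\Lambda(\epsilon Nm)$.

\begin{proposition}\label{family}
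There exist $\epsilon,c>0$ with the following property. Let $m,N,\cE>0$ be real, and let $u_\xi:X\to[0,1]$ be Lipschitz functions depending measurably on a point $\xi$ of a probability space. Suppose that
\begin{enumerate}
\item $\mu(u_\xi>0)\le\frac12$, $\ m\le\mu(u_\xi=1)\le2m$ and $\int_X|\nabla u_\xi|^2d\mu\le\cE$ for every $\xi$,
\item $\bP(u_\xi(y)>0)\le1/N$ for every $y\in X$.
\end{enumerate}
Then $Nm\le1$ and
$$\cE\ge\frac{c\,m^{1-1/n}}{\Lambda(\epsilon Nm)} .$$
\end{proposition}

We will use the uniform law of large numbers of Vapnik-Chervonenkis and Dudley in the following form \cite[Theorem 8.3.23]{Ve}. Let $x_1,\dots,x_J$ be independent points with law $\nu$, and let $\mathcal S$ be a class of sets of VC dimension at most $d$, where $d\ge1$. Then
\begin{equation}\label{VC}
\bE\sup_{S\in\mathcal S}\Big|\frac1J\sum_{j=1}^J\one_S(x_j)-\nu(S)\Big|\le C\sqrt{d/J},
\end{equation}
with $C$ absolute. The positivity sets of the functions in a real vector space of dimension $d$ form a class of VC dimension at most $d$.

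\begin{proof}[Proof of Proposition \ref{family}]
Put $s=Nm$. Integrating (2) over $X$ gives $s\le1$. Let $\kappa$ be the reciprocal of twice the number of our charts. We fix $\epsilon\le\epsilon_0$ with $(72n+12)\epsilon\le\kappa/20$, and set
$$t=F^*(\epsilon s),\qquad L=\Lambda(\epsilon s)=t+\log\frac e{\epsilon s}\ge1 .$$
Three more constants $\delta$, $C_2$, $C_1$ will be chosen, in this order, depending only on $(X,\omega_X)$. In this proof the constants denoted by $C$ do not depend on them.

Suppose first that $N\le e^{C_1L}$. By (2), the expectation of $\mu(\{F>t\}\cap\{u_\xi>0\})$ is at most $\epsilon s/N=\epsilon m$. So Proposition \ref{cap} applies to some $u_\xi$. Since $t+\log(e/m)\le(1+C_1)L$, the assertion follows. We may therefore assume that $N>e^{C_1L}$.

\medskip\noindent{\bf Step 1. The background metric and the parameters.} Let $E_\xi=\{u_\xi=1\}$, and define probability measures
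$$\nu_\xi=\frac{\mu|_{E_\xi}}{\mu(E_\xi)},\qquad\nu=\bE\,\nu_\xi\le\frac\mu s .$$
Choose a smooth $\rho_0>0$ with $\int_X\rho_0\,d\mu=1$ and $\int_X|\rho_0-d\nu/d\mu|\,d\mu\le\epsilon$. By Yau's theorem \cite{Y}, there is a K\"ahler metric $\omega_0=\theta+\ddbar\varphi_0$ with $\omega_0^n=\rho_0\omega^n$ and $\sup\varphi_0=0$.

By Lemma \ref{tail}, the complement of $Y_0=\{F\le t\}\cap\{\varphi_0\ge-C_*L\}$ has $\mu$-measure at most $2\epsilon s$. Hence $\nu(Y_0)\ge1/2$, and in one of the charts the set $Y=Y_0\cap B_1$ has $\nu(Y)\ge\kappa$. Let $\Phi=\gamma(\varphi_0)$, where $\gamma\ge-C_*L-1$ is smooth, convex and non-decreasing, and is the identity on $[-C_*L,\infty)$. Then $\Phi\in\PSH(X,C_0\omega_X)$, $\ \varphi_0\le\Phi\le0$, $\ \Phi\ge-(C_*+1)L$, and $\Phi=\varphi_0$ on $Y$.

We set
$$J=\Big\lfloor\frac{\epsilon(\epsilon s)^n}m\Big\rfloor,\qquad k=\delta J^{1/n},\qquad T=\frac{C_2L}k .$$
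Since $\epsilon s\ge e^{1-L}$, for $C_1\ge n+1$ we have
\begin{equation}\label{param}
J\ge e^{(C_1-n-1)L},\qquad\frac JN\le\frac\epsilon2,\qquad\frac{e^t}{Jm}\le e^{(n+1)L},\qquad\Big(\frac{Jm}\epsilon\Big)^{1/n}\le\epsilon s .
\end{equation}
In particular $k\ge k_0$ and $2T\le1$ when $C_1$ is large. Let $W$ be the space which Proposition \ref{approx} assigns to $\Phi$ and $k$, with $(C_*+1)L$ in place of $L$. The class
$$\mathcal S=\big\{Y\cap\{w>1\}:w\in W\big\}$$
has VC dimension at most $\dim W+1\le C\delta^nJ+1$. We choose $\delta$ so small that the right side of (\ref{VC}) is at most $\epsilon/2$ when $C_1$ is large.

\medskip\noindent{\bf Step 2. A random selection.} Choose $\xi_1,\dots,\xi_J$ independently, and put
$$u=\max_ju_{\xi_j},\qquad E=\bigcup_jE_{\xi_j},\qquad\bar\nu=\frac1J\sum_j\nu_{\xi_j},\qquad\nu'=\frac{\mu|_E}{Jm}.$$
Given the $\xi_j$, choose points $x_j$ independently with laws $\nu_{\xi_j}$. Unconditionally, the $x_j$ are independent with law $\nu$. Thus (\ref{VC}) and Jensen's inequality give $\bE\sup_{\mathcal S}|\bar\nu(S)-\nu(S)|\le\epsilon/2$.

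Let $O$ be the set of points which lie in $E_{\xi_j}$ for two or more indices $j$. Then $\bar\nu\le\nu'$ outside $O$, and $\bE\bar\nu(O)\le J/N\le\epsilon/2$ by (2). So the non-negative random variable $\sup_{\mathcal S}(\nu(S)-\nu'(S))$ has expectation at most $\epsilon$. Also, (2) gives
$$\bE\int_Xu^2\tr_\omega\omega_0\,d\mu\le\frac JN\int_X\tr_\omega\omega_0\,d\mu=\frac{nJ}N .$$
By Markov's inequality we can fix $\xi_1,\dots,\xi_J$ so that
\begin{equation}\label{sample}
\nu'(S)\ge\nu(S)-3\epsilon\quad\text{for all }S\in\mathcal S,\qquad\int_Xu^2\tr_\omega\omega_0\,d\mu\le\frac{3nJ}N .
\end{equation}

\medskip\noindent{\bf Step 3. The auxiliary equation.} The set $E$ is compact and $\mu(E)\le2Jm$. Choose a smooth $\chi\ge\one_E$ with $\int_X\chi\,d\mu\le3Jm$, and solve
$$(\omega_0+\ddbar h)^n=e^{h/T}\Big(\omega_0^n+\frac\epsilon{Jm}\chi\,\omega^n\Big)$$
by (\ref{AY}). Then $h\le0$, and integration of the equation gives $\int_X(1-e^{h/T})\rho_0\,d\mu\le3\epsilon$. Consequently
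\begin{equation}\label{high}
\nu(h<-T)\le\epsilon+\frac{3\epsilon}{1-e^{-1}}\le6\epsilon .
\end{equation}

Next, $\Delta h=\tr_\omega(\omega_0+\ddbar h)-\tr_\omega\omega_0$. The first term is positive, and it is at least $(\epsilon/8Jm)^{1/n}$ on $E\cap\{h\ge-2T\}$. We also have $\int_X|\nabla u|^2d\mu\le J\cE$ and $u=1$ on $E$. Lemma \ref{barrier} and (\ref{sample}) therefore give
$$TJ\cE\ge\frac13\Big(\frac\epsilon{8Jm}\Big)^{1/n}Jm\;\nu'(h\ge-2T)-\frac{3nJ}N .$$
By the definition of $T$ and the last inequality in (\ref{param}), this implies
\begin{equation}\label{low}
\nu'(h\ge-2T)\le\frac{24\,C_2}{\delta\epsilon^{1/n}}\,L\,m^{1/n-1}\cE+72n\epsilon .
\end{equation}

\medskip\noindent{\bf Step 4. A lower bound for $\nu'(h\ge-2T)$.} The function $\Psi=\max(\varphi_0+h,\Phi-2T)$ is $C_0\omega_X$-plurisubharmonic and lies between $\Phi-1$ and $\Phi$. On $Y$ we have $\Psi-\Phi=\max(h,-2T)$. Let $g$ and $w$ be given by Proposition \ref{approx} for $\Psi$ and the measure $\nu|_Y$. Put $\eta=e^{-kT/2}=e^{-C_2L/2}$ and
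$$Z_1=Y\cap\{h<-2T\}\cap\{g>\eta/4\},\qquad Z_2=Y\cap\{|g-w|>\eta/4\}.$$
On $Y$ we have $\mu\le e^t\mu_X$, so both $\nu$ and $\nu'$ are at most $e^{(n+1)L}\mu_X$ there, by (\ref{param}). On $Z_1$ we have $e^{k(\Phi-\Psi)}=\eta^{-4}$. Parts (2) and (3) of Proposition \ref{approx} thus yield
$$\nu'(Z_1)\le CL^ne^{(n+1-C_2)L},\qquad\nu(Z_2)+\nu'(Z_2)\le\frac{CL^ne^{(n+1+C_2)L}}k .$$
We choose $C_2$ so that the first bound is at most $\epsilon$ for all $L\ge1$. As $k\ge\delta e^{(C_1-n-1)L/n}$, we can then choose $C_1$ so that the second is at most $\epsilon$ as well.

Consider the set $S=Y\cap\{w>\eta/2\}$, which belongs to $\mathcal S$. By Proposition \ref{approx}(1) and (\ref{high}), we have $\nu(Y\cap\{g\ge\eta\})\ge\kappa/10-6\epsilon$. Hence $\nu(S)\ge\kappa/10-7\epsilon$, and (\ref{sample}) gives $\nu'(S)\ge\kappa/10-10\epsilon$. Since $S\subset Z_1\cup Z_2\cup\{h\ge-2T\}$, we obtain
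$$\nu'(h\ge-2T)\ge\frac\kappa{10}-12\epsilon .$$
In view of (\ref{low}) and the choice of $\epsilon$, we conclude that $L\,m^{1/n-1}\cE\ge c$.
\end{proof}

\section{Covering and eigenvalue estimates}\label{seccov}

\begin{proof}[Proof of Theorem \ref{main2}(a) and (b)]
Suppose that $X$ contains $M\ge2$ disjoint balls of radius $R$. At least $M/2$ of them have measure at most $v=\min(1/2,2/M)$, and we discard the others. Decompose the $i$-th remaining ball as in (\ref{shells}), with widths $w_{i,j}$. For fixed $j$, let $w^*_{1,j}\ge w^*_{2,j}\ge\cdots$ be these widths in decreasing order.

If $w^*_{l,j}>0$, we apply Proposition \ref{family} to the $l$ functions in (\ref{shells2}) with the largest widths. We use the uniform probability on this finite family, with $N=l$, $m=v_{j+1}$ and $\cE=v_j/(w^*_{l,j})^2$. The result is
$$w^*_{l,j}\le C\big(v_j^{1/n}\Lambda(\epsilon lv_{j+1})\big)^{1/2}.$$
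Since $lv/2\le1$, (\ref{dyadic}) gives $\sum_jw^*_{l,j}\le Cl^{-1/2n}\cD$. Therefore
$$\frac M2R\le\sum_{l,j}w^*_{l,j}\le C\cD\sum_{l\le M}l^{-1/2n}\le C\cD M^{1-1/2n},$$
that is, $R\le C\cD M^{-1/2n}$. It follows that for $R=C\cD N^{-1/2n}$, with the same $C$, a maximal $2R$-separated set has at most $N$ points. This proves (a).

For (b), use (a) to cover $X$ by at most $1+C\cD^{2n}R^{-2n}$ balls of radius $R/2$. If $x$ lies in one of these balls, then $B_\omega(x,R)$ contains that ball. Hence each ball contributes at most $1$ to the integral.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}(c)]
Let $\cP=\int_0^1\Lambda^nds$, so that $\cP\le C(1+\cN_n(\omega))$. For a smooth $f$ and $j\in\mathbb Z$ put
$$u_j[f]=\min\{1,(2^{1-j}f-1)_+\}.$$
This function is positive where $f>2^{j-1}$ and equals $1$ where $f\ge2^j$. Moreover
\begin{equation}\label{trunc}
\sum_j4^{j-1}\int_X|\nabla u_j[f]|^2d\mu\le\int_X|\nabla f|^2d\mu .
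\end{equation}

\noindent{\bf Step 1.} Suppose $f$ has median zero. Since $s\Lambda(s)^n\le\cP$, (\ref{cap1}) gives $\mu(f\ge2^j)\le C\cP^{1/n}\int_X|\nabla u_j[f]|^2d\mu$. We multiply by $4^{j+1}$, sum over $j$, and do the same for $-f$. This gives $\int_Xf^2d\mu\le C\cP^{1/n}\int_X|\nabla f|^2d\mu$, and so $\lambda_1\ge c\cP^{-1/n}$.

\medskip\noindent{\bf Step 2.} Let $P=P_t(x,y)$ be the heat kernel with respect to $\mu$. It is positive and has integral $1$ in each variable. Put
$$Z(t)=\sum_{i\ge0}e^{-2t\lambda_i}=\iint P^2d\mu\,d\mu,\qquad\text{so that}\quad-Z'(t)=2\iint|\nabla_yP|^2d\mu\,d\mu .$$
We claim that for every $\lambda>0$,
\begin{equation}\label{nash}
Z\le4+C\lambda^n\cP-\frac{Z'}{2\lambda}.
\end{equation}
For $j\ge2$ let $u_{x,j}=u_j[P(x,\cdot)]$ and $m_j(x)=\mu(u_{x,j}=1)\le2^{-j}$. Then $\mu(u_{x,j}>0)\le2^{1-j}\le1/2$, and
$$Z\le4+\sum_{j\ge2}4^{j+1}\int_Xm_j(x)\,d\mu(x).$$
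By (\ref{trunc}), the pairs $(x,j)$ with $\int_X|\nabla u_{x,j}|^2d\mu>16\lambda m_j(x)$ contribute at most $-Z'/2\lambda$ to this sum.

For $m\le2^{-j}$ a power of $2$, let $X_{j,m}$ be the set of the remaining $x$ with $m\le m_j(x)<2m$. If it has positive measure, choose $x$ at random in $X_{j,m}$ according to $\mu$. For each $y$ we have $\mu\{x:P(x,y)>2^{j-1}\}\le2^{1-j}$. So Proposition \ref{family} applies with $N=2^{j-1}\mu(X_{j,m})$ and $\cE=32\lambda m$. It gives $\Lambda(\epsilon Nm)\ge c/(\lambda m^{1/n})$, and hence
$$\epsilon Nm\le\sigma(m):=\big|\{s\in(0,1]:\Lambda(s)\ge c/(\lambda m^{1/n})\}\big| .$$
The contribution of $X_{j,m}$ is thus at most $4^{j+1}\cdot2m\,\mu(X_{j,m})=2^{j+4}Nm\le C2^j\sigma(m)$. Summing first over the $j$ with $2^j\le1/m$, and then over $m$, we obtain at most
$$C\sum_m\frac{\sigma(m)}m\le C\int_0^1\big(\lambda\Lambda(s)\big)^nds=C\lambda^n\cP .$$
This proves (\ref{nash}).

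\medskip\noindent{\bf Step 3.} We conclude by Nash's argument \cite{Na}. As long as $Z\ge16$, choose $\lambda$ in (\ref{nash}) so that $C\lambda^n\cP=Z/4$. This gives $-Z'\ge c\cP^{-1/n}Z^{1+1/n}$. Since $Z$ is decreasing, integration yields $Z(t)\le\max(16,C\cP t^{-n})$ for all $t>0$. At $t=1/2\lambda_j$ we have $Z(t)\ge(j+1)/e$. Hence $j\le C\cP\lambda_j^n$ for $j\ge44$. Smaller $j$ are covered by Step 1.
\end{proof}

\section{Radial examples and the Orlicz criterion}

Radial metrics were used to test optimality in \cite{GGZ,ZZ2,GSS}. We adapt the construction to an arbitrary profile.

\begin{proof}[Proof of Theorem \ref{main3}]
Fix a K\"ahler metric $\omega_1\in[\omega_X]$ which is Euclidean on some coordinate ball. It is obtained by cutting off the terms of order at least three in a local potential of $\omega_X$. Given $N$, this ball contains $N+1$ disjoint closed balls of radius $r=cN^{-1/2n}$ and of total $\omega_1^n$-measure at most $1/2$. Let $b$ be the measure of one of them. We modify $\omega_1$ in the same way in each ball, using coordinates in which the ball is $\{|z|\le1\}$ and $\omega_1=r^2\ddbar|z|^2$.

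Fix $0<v\le1/2$ and an integer $J\ge0$. For $j\ge0$ put
$$y_j=2^{-j}v,\qquad\Lambda_j=\log(e/y_j)+\ell(y_j),\qquad d_j=\Lambda_j-\Lambda_{j-1}\ge0,$$
with $\Lambda_{-1}=0$. Let $\beta\ge0$ be a fixed smooth function of integral $1$ with compact support in $(\frac12,1)$. Let $q:(0,1]\to[\frac12,1]$ be smooth, equal to $1$ near $0$ and near $1$, and equal to $\frac12$ on $[y_{J+1},\frac12]$. Its restriction to $[\frac12,1]$ is fixed once and for all. Define a decreasing diffeomorphism $\tau:(0,1]\to[0,\infty)$ by
$$\tau(1)=0,\qquad-n\tau'(y)=\frac{q(y)}y+\frac14\sum_{j=0}^J\frac{d_j}{y_j}\beta\Big(\frac y{y_j}\Big).$$
Put $t=\log|z|^2$, and regard $y$ as a function of $z$ through $t=-\tau(y)$. Let $\chi(t)$ satisfy $\chi'=y^{1/n}$, and set $\omega=r^2\ddbar\chi$. Near $z=0$, $\chi$ is a positive multiple of $|z|^2$ plus a constant. Near $|z|=1$, it is $|z|^2$ plus a constant. The eigenvalues of $\omega$ relative to $\omega_1$ are $\chi'e^{-t}$, with multiplicity $n-1$, and $\chi''e^{-t}$, where $\chi''=y^{1/n-1}/(n|\tau'|)>0$. Hence $\omega$ extends by $\omega_1$ to a K\"ahler metric in $[\omega_X]$. In each ball
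$$\mu(y<s)=bs,\qquad\frac{\omega^n}{\omega_1^n}=\frac{e^{n\tau}}{n|\tau'|}\le2ye^{n\tau}.$$

For $y\ge v$ we have $\log y+n\tau\le0$. For $y_{j+1}\le y\le y_j$ with $j\le J$,
$$\log y+n\tau\le\tfrac12\log(2y)+\tfrac14\Lambda_j\le1+\tfrac14\ell(y).$$
For $y\le y_{J+1}$, the left side is at most its value at $y_{J+1}$. So $F\le C+\ell(y)/4$ in the balls, and $F\le C$ elsewhere. It follows that $F^*\le C+\ell/4\le\max(2C,\ell)$. Thus $\omega\in\mathcal K_\ell$, after renaming the constant.

\smallskip
In each ball, $\{y<v\}$ is a geodesic ball of measure $bv\le v$ about the center. Its radius is
$$R=c\,r\int_0^v\big(y^{1/n-1}|\tau'|\big)^{1/2}dy\ge c\,r\sum_{j\le J}y_j^{1/2n}d_j^{1/2}\ge c\,r\sum_{j\le J}y_j^{1/2n}\Lambda_j^{1/2}.$$
The last step uses $\Lambda_j^{1/2}\le\sum_{i\le j}d_i^{1/2}$ and the geometric decay of $y_j$. By (\ref{dyadic}), the limit of the right side as $J\to\infty$ is at least $c\,r\cD_\ell(v)$. Taking $N=1$ proves (c); the case $v>1/2$ follows from the case $v=1/2$. The $N+1$ centers are at mutual distance at least $2R$, so $r_N(\omega)\ge R$. Taking $v=1/2$ proves (b).

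For (a), let $N=1$, $v=1/2$, and let $x$ be one of the centers. Applying (\ref{green}) to $d_\omega(x,\cdot)$ gives
$$\int_X|\nabla\sG|\,d\mu\ge\int_Xd_\omega(x,\cdot)\,d\mu\ge R/2 .$$
Next, normalize $\chi$ to vanish at $y=1/2$. Let $u=\zeta(y)\chi$ in the ball about $x$ and $u=0$ elsewhere, where $\zeta$ is a fixed cut-off function, equal to $1$ for $y\le1/2$ and to $0$ near $y=1$. We have $\Delta\chi=n/r^2$, and the construction on $\{y\ge1/2\}$ does not depend on $\ell$ or $J$. Hence $|\Delta u|\le C$. Also $u\ge u(x)$ everywhere, and $u\ge0$ on a set of measure at least $1/2$. Therefore
$$C\int_X|\sG|\,d\mu\ge\int_Xu\,d\mu-u(x)\ge\frac12\int_0^{1/2}y^{1/n}|\tau'|\,dy\ge c\sum_{j\le J}y_j^{1/n}\Lambda_j .$$
Letting $J\to\infty$ proves (a).

For (d), let $N=1$. In each of the two balls consider the function $u$ which equals $1$ for $y\le y_1$, vanishes for $y\ge y_0$, and is affine in $t$ in between. The $t$-interval in between has length at least $\Lambda_0/4n$. So
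$$\int_X|\nabla u|^2d\mu=\frac{nb}{r^2}\int(\chi')^{n-1}u'(t)^2dt\le\frac{Cv^{1-1/n}}{\Lambda_0},\qquad\int_Xu^2d\mu\ge\frac{bv}2 .$$
The two functions have disjoint supports, and hence $\lambda_1\le C/(v^{1/n}\Lambda_0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{orlicz}]
Let $b=1/2$ for (a) and $b=1$ for (b). Put $a_j=\mu(2^j<F\le2^{j+1})$ for $j\ge0$. We have
$$\int_0^1\big(s^{1/n}F^*(s)\big)^b\frac{ds}s=n\int_0^\infty\mu(F>t)^{b/n}\,t^{b-1}dt .$$
Therefore $\cD_\omega$ (for $b=1/2$) and $\cG_\omega$ (for $b=1$) are comparable to $1+\sum_j2^{jb}a_j^{b/n}$. By H\"older's inequality,
\begin{equation}\label{holder}
\sum_j2^{jb}a_j^{b/n}\le\Big(\sum_ja_jQ(2^j)\Big)^{\frac bn}\Big(\sum_j\Big(\frac{2^{jn}}{Q(2^j)}\Big)^{\frac b{n-b}}\Big)^{1-\frac bn},
\end{equation}
where the last factor means $\sup_j2^j/Q(2^j)$ when $n=b=1$. The first sum on the right is at most $K$. Since $Q$ is monotone, the last factor is finite exactly when the stated condition holds. Theorem \ref{main1} then gives the required bounds.

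Under (\ref{cond1}), the same inequality shows that the tails of $\sum_j2^{j/2}a_j^{1/2n}$ are uniformly small on $\mathcal V_Q(A,K)$. Hence $\cD_\omega(v)\to0$ uniformly as $v\to0$, and Theorem \ref{main1}(c) gives the lower bound for the volume.

Conversely, suppose that the last factor in (\ref{holder}) is infinite. By the converse of H\"older's inequality, there are $a_j\ge0$ with $\sum a_jQ(2^j)\le Q(0)$ and $\sum2^{jb}a_j^{b/n}=\infty$. In particular $\sum a_j\le1$. Let $\ell$ be the non-increasing function on $(0,1]$ which equals $2^j$ on an interval of length $a_j$ for each $j$, and vanishes elsewhere. Then $\cD_\ell=\infty$ if $b=1/2$, and $\cG_\ell=\infty$ if $b=1$. For $\omega\in\mathcal K_\ell$ we have $I_\omega=1$ and
$$\int_XQ(F_+)\,d\mu=\int_0^1Q(F^*)\,ds\le Q(C)+Q(0).$$
By Theorem \ref{main3}(a) and (b), the quantities in question are unbounded on $\mathcal V_Q(1,Q(C)+Q(0))$. For $-V_\omega\inf G$ we use here that $\int_X|G(x,\cdot)|\omega^n\le-2V_\omega\inf G$.
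\end{proof}

\end{document}
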